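\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{corollary3}{Corollary 3}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Splitting and shielding along unbounded MOTS]{Splitting and shielding along unbounded marginally outer trapped surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how a non-compact marginally outer trapped surface (MOTS) constrains the surrounding initial data under the dominant energy condition. With no assumption at infinity, we show that a weakly outermost MOTS carrying a loop that is essential in its exterior is a leaf of a foliation by complete flat MOTS with parallel null normal direction. An explicit example shows that the topological hypothesis is needed, in contrast with the time-symmetric case. For asymptotically flat data of any order $q>1/2$, we then prove that an unbounded stable MOTS is weakly outermost if and only if its whole exterior is a slice of Minkowski spacetime. Thus gravitational shielding is the only source of such surfaces. We deduce the spacetime version of Schoen's conjecture on area-minimizing surfaces in asymptotically flat three-manifolds.
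\end{abstract}

\maketitle

\section{Introduction}

The boundary of a black hole is detected in an initial data set $(M,g,k)$ by a marginally outer trapped surface. When this surface is closed, the effect of the dominant energy condition (DEC) is well understood. A stable MOTS is a sphere or a flat torus, by Hawking's theorem (see \cite{GS06}), and Galloway \cite{Gal08,Gal18} proved that a weakly outermost torus is a leaf of a foliation by MOTS. Global versions for compact data are due to Eichmair, Galloway and Mendes \cite{EGM21}.

Unbounded MOTS appear as boundaries of unbounded trapped regions, as limits of solutions of the Plateau problem, and as blow-up sets of Jang's equation. Carlotto \cite{Car16} proved two theorems about them. First, a complete non-compact stable MOTS is conformally a plane or a cylinder, and a cylinder is infinitesimally rigid. Second, data in boosted harmonic asymptotics contain no properly embedded unbounded stable MOTS, unless they are a slice of Minkowski spacetime. The first theorem gives no information away from the surface. The second is false for general asymptotically flat data, because the solutions of Carlotto and Schoen \cite{CS16} are trivial outside a cone and so contain stable planes.

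When $k=0$, both limitations disappear if \textsl{stable} is replaced by \textsl{area-minimizing}. A complete three-manifold of non-negative scalar curvature containing an area-minimizing cylinder is flat, by Chodosh, Eichmair and Moraru \cite{CEM19}. An asymptotically flat one containing an unbounded area-minimizing boundary is Euclidean; this was conjectured by Schoen and proved by Chodosh and Eichmair \cite{CCE16}. Both proofs compare areas, and MOTS are not critical points of any such functional. The purpose of this article is to determine what becomes of these two theorems when $k\neq0$. As far as we know, neither question had been answered.

We call a surface $\Sigma$ \textsl{dividing} if it is connected, non-compact and properly embedded, and separates $M$ into an interior $M_-$ and an exterior $M_+$. We use two substitutes for area minimization, both defined in Section \ref{sec:def}. A dividing MOTS is \textsl{weakly outermost} if no bounded domain with outer trapped boundary in $M_+$ protrudes across it. This extends the usual notion for closed horizons. It is \textsl{outer calibrated} if its normal extends to $M_+$ as a vector field of length at most one that satisfies a one-sided form of Jang's equation. For $k=0$ this means precisely that $\Sigma$ is outward area-minimizing.

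Our first result makes no assumption at infinity beyond completeness.

\begin{theorem1}
\mbox{}
\begin{enumerate}
\item Let $\Sigma$ be a weakly outermost dividing MOTS in a three-dimensional initial data set satisfying the DEC on $M_+$. Suppose that some loop in $\Sigma$ is not contractible in $M_+$. Then $\Sigma$ is a flat cylinder, and a neighbourhood $U$ of $\Sigma$ in $M_+$ is smoothly foliated by complete, properly embedded, flat MOTS with vanishing null second fundamental form. Their unit normal $\nu$ satisfies $J=-\mu\,\nu^\flat$ and
\begin{equation}\label{eq:parallel}
\nabla_Y\nu=-k(Y)+k(Y,\nu)\nu\qquad\text{for all }Y\in TU.
\end{equation}
\item There are initial data on $S^2\times\R$, invariant under translations and globally foliated by MOTS, with the following properties. One leaf $\Sigma$ is a dividing cylinder, which is weakly outermost, weakly innermost, and calibrated on both sides. The strict inequality $\mu>|J|$ holds at every point off $\Sigma$.
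\end{enumerate}
\end{theorem1}

Equation \eqref{eq:parallel} says that the outgoing null normal direction is parallel throughout $U$. For $k=0$ it says that $U$ is a flat product. Part (1) is the non-compact counterpart of Galloway's theorem and, like that theorem, it concerns a neighbourhood of $\Sigma$. Part (2) shows that the direct analogue of the theorem of \cite{CEM19} is false, even locally and even with bounded geometry. On the way to part (1) we extend the regularity theorem of Andersson and Metzger for the trapped region to non-compact data without an outer barrier (Proposition \ref{pro:hull}).

In asymptotically flat data the rigidity is global, and no topological hypothesis on $M_+$ is needed. The next statement is our main result.

\begin{theorem2}
Let $(M,g,k)$ be a three-dimensional asymptotically flat initial data set of order $q>1/2$. Let $\Sigma$ be a stable dividing MOTS, and assume the DEC on $M_+$. The following are equivalent:
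\begin{enumerate}
\item[(a)] $\Sigma$ is weakly outermost;
\item[(b)] $\Sigma$ is outer calibrated;
\item[(c)] $(M_+,g)$ embeds isometrically in Minkowski spacetime with second fundamental form $k$.
\end{enumerate}
In that case $M_+$ is diffeomorphic to a half-space and $\Sigma$ is a section of a null hyperplane.
\end{theorem2}

Stability is automatic in case (a). The theorem is a converse to the construction of \cite{CS16}: an unbounded outermost MOTS exists only if the gravitational field is completely shielded from its exterior. The data of \cite{CS16} also show that it is sharp. A plane disjoint from the cone satisfies (a)--(c) when its normal points away from the cone, so $M_-$ need not be trivial. With the opposite normal it is stable but satisfies none of (a)--(c). Applying the theorem on both sides, we obtain the spacetime version of Schoen's conjecture.

\begin{corollary3}
Let $(M,g,k)$ be a three-dimensional asymptotically flat initial data set of order $q>1/2$ satisfying the DEC. Suppose that it contains a stable dividing MOTS which is weakly outermost or outer calibrated, and also weakly innermost or inner calibrated. Then $(M,g,k)$ is a slice of Minkowski spacetime.
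\end{corollary3}

For $k=0$ this is the Chodosh--Eichmair theorem for connected boundaries, with a different proof. In higher dimensions the statement already fails for $k=0$; see \cite{EK23,HSY26}. The corollary also excludes unbounded dividing blow-up surfaces for Jang's equation in non-trivial data (Remark \ref{rem:jang}).

Let us describe the proofs. For Theorem 1 we use a local conformal perturbation of the kind employed in \cite{AR89,Liu13,CCE16,CEM19}. The area comparison of those papers is replaced by the monotone dependence of the trapped region on the data. For Theorem 2 we attach a number $m_+$ to the exterior of $\Sigma$, namely the normalized total null expansion of distant planes parallel to $\Sigma$. The main point is that each of (a) and (b) forces $m_+\le0$, by an argument carried out entirely near infinity. The planes play the role of the barriers in \cite{SY79,EHLS16}, but with general asymptotics their expansion has no pointwise sign and only its integral can be used. Witten's method \cite{Wit81,PT82} gives $m_+\geq0$. This is a positive mass inequality for a half-space, of the type proved in \cite{ALM21,Cha23}. Equality produces a parallel null vector, and we finish with a Liouville argument in the spirit of \cite{BC96,HZ23}.

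\section{Definitions and preliminaries}\label{sec:def}

\subsection{Initial data}
An \textsl{initial data set} consists of a smooth, connected, oriented, complete Riemannian three-manifold $(M,g)$ without boundary and a smooth symmetric two-tensor $k$. We write $k(Y)$ for the vector dual to $k(Y,\cdot)$, and set
\[
\mu=\tfrac12\big(R_g+(\tr k)^2-|k|^2\big),\qquad J=\Div\big(k-(\tr k)g\big).
\]
The DEC is the inequality $\mu\geq|J|$.

The data are \textsl{asymptotically flat of order $q$} if $\mu,J\in L^1$ and the complement of a compact set is a finite union of ends, each diffeomorphic to the exterior of a ball in $\R^3$, on which
\[
g_{ij}-\delta_{ij}=O_2(r^{-q}),\qquad k_{ij}=O_1(r^{-1-q}),\qquad r=|x|.
\]
By lowering $q$ we may assume that $1/2<q<1$.

\subsection{Stable MOTS}
Let $S$ be a surface with unit normal $\nu$, second fundamental form $A=\nabla\nu$ and Gauss curvature $K$. Its null second fundamental form is $\chi=A+k|_S$ and its expansion is $\theta=\tr\chi$. It is a MOTS if $\theta=0$. In that case the derivative of $\theta$ in the direction $\varphi\nu$ is \cite{AMS08}
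\[
L\varphi=-\Delta\varphi+2\langle X,\nabla\varphi\rangle+\big(K-Q+\Div X-|X|^2\big)\varphi ,
\]
where $X$ is the tangential part of $k(\nu)$ and $Q=\mu+J(\nu)+\frac12|\chi|^2$. For $\varphi>0$ this can be written
\begin{equation}\label{eq:Y}
L\varphi/\varphi=\Div Y-|Y|^2+K-Q,\qquad Y=X-\nabla\log\varphi .
\end{equation}
A MOTS is \textsl{stable} if the principal Dirichlet eigenvalue of $L$ is non-negative on every compact smooth domain. By \cite{GS06}, stability implies
\begin{equation}\label{eq:stab}
\int_S Qf^2\le\int_S|\nabla f|^2+Kf^2\qquad\text{for all }f\in C^{0,1}_c(S).
\end{equation}

We shall use the local curvature estimate for stable MOTS \cite{AM10}: away from the boundary of $S$, $|A|$ is bounded in terms of local $C^2$ bounds for $g$ and $C^1$ bounds for $k$. Only \eqref{eq:stab} is needed for this. Indeed, a blow-up limit would be a complete two-sided stable minimal surface in $\R^3$, hence a plane \cite{FS80}.

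\begin{lemma}\label{lem:inf}
Let $S$ be a complete connected stable MOTS along which $\mu+J(\nu)\geq0$.
\begin{enumerate}
\item If $S$ is non-compact, then $\int_SQ\le2\pi$.
\item If $S$ is not simply connected, then it is a flat cylinder or torus and $Q=0$. Moreover, every positive solution of $L\varphi=0$ satisfies $\nabla\log\varphi=X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $S$ is non-compact. By \cite[Section 3]{Car16}, which follows \cite{FC85} and uses only \eqref{eq:stab} and $Q\ge 0$, there is $v>0$ with $\Delta v=(K-Q)v$ such that $v^2g|_S$ is complete. The curvature form of this metric is $(Q+|\nabla\log v|^2)\,dA$. The Cohn-Vossen inequality gives (1). If $S$ is not simply connected, it also shows that $Q=0$ and $v$ is constant, so that $K=0$.

If $S$ is closed and not a sphere, then $f=1$ in \eqref{eq:stab} gives $Q=0$ and $\int K=0$. Thus $f=1$ minimizes the right-hand side, and $K=0$.

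In both cases \eqref{eq:Y} becomes $\Div Y=|Y|^2$. Hence $\int|Y|^2f^2\le4\int|\nabla f|^2$ for compactly supported $f$, and so $Y=0$.
\end{proof}

\subsection{Outermost and calibrated surfaces}
For a dividing surface $\Sigma$, the sets $M_\pm$ are the closures of the two components of $M\setminus\Sigma$. The normal $\nu$ points into $M_+$, and we put $E=M\setminus M_+$.

\begin{definition}
A \textsl{cap} over an open set $E\subset M$ is a bounded open set $D$ with smooth boundary such that $\theta<0$ on $\partial D\setminus E$, for the normal pointing out of $D$. A dividing MOTS $\Sigma$ is \textsl{weakly outermost} if no cap over $E=M\setminus M_+$ meets $\Sigma$.
\end{definition}

\begin{lemma}\label{lem:stable}
A weakly outermost dividing MOTS is stable.
\end{lemma}

\begin{proof}
Suppose that $L$ has a negative principal eigenvalue on $\Omega\subset\Sigma$, with eigenfunction $\varphi\geq0$. Choose a smooth $h$ with $h>0$ and $Lh>0$ along $\partial\Omega$. For small $\delta>0$, the function $w=\varphi-\delta h$ is positive somewhere, is negative on $\partial\Omega$, and satisfies $Lw<0$ on $\ov\Omega$. For small $\e>0$ the normal graph of $\e w$ has $\theta<0$ and its boundary lies in $E$. Closing it up inside $E$ gives a cap that meets $\Sigma$.
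\end{proof}

For a tangent vector $V$ with $|V|\le1$, set
\[
P(V)=\tr k-k(V,V)+|k|\,(1-|V|^2).
\]
This function is concave in $V$. For a unit vector it is the trace of $k$ on $V^\perp$.

\begin{definition}
A dividing MOTS $\Sigma$ is \textsl{outer calibrated} if there is a measurable vector field $V$ on $M_+$ with $|V|\le1$ such that
\begin{equation}\label{eq:cal}
\int_\Sigma f\le\int_{M_+}-\langle V,\nabla f\rangle+fP(V)\qquad\text{for all }0\le f\in C_c^{0,1}(M_+).
\end{equation}
We say that $\Sigma$ is \textsl{weakly innermost}, or \textsl{inner calibrated}, if it is weakly outermost, or outer calibrated, after $(k,\nu)$ is replaced by $(-k,-\nu)$.
\end{definition}

Condition \eqref{eq:cal} is the weak form of $\Div V+P(V)\geq0$ with $V=\nu$ on $\Sigma$. Vector fields are used in a similar way in Moore's weak formulation of inverse null mean curvature flow \cite{Moo14}. When $k=0$, the coarea formula shows that $\Sigma$ is outward area-minimizing if and only if $\int_\Sigma|f|\le\int_{M_+}|\nabla f|$ for all $f\in C^{0,1}_c(M_+)$. By the Hahn--Banach theorem, this is equivalent to the existence of $V$.

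\begin{remark}\label{rem:jang}
Let $f_j$ solve Jang's equation on domains exhausting $M$. Then $V_j=-\nabla f_j/\sqrt{1+|\nabla f_j|^2}$ satisfies $\Div V_j+\tr k-k(V_j,V_j)=0$. Suppose that a sheet of the graphs converges locally smoothly to $\Sigma\times\R$, with $\Sigma$ dividing. The level surfaces of this sheet converge to $\Sigma$, and along them $V_j$ converges to a unit normal $\nu$. Integrate by parts on either side of these surfaces and pass to a weak-$*$ limit, using the concavity of $P$. It follows that $\Sigma$ is calibrated on both sides. It also satisfies \eqref{eq:stab}, by \cite{SY81}. Since Section \ref{sec:af} uses stability only through \eqref{eq:stab}, Corollary 3 applies to $\Sigma$.
\end{remark}

\section{Splitting along an outermost cylinder}\label{sec:split}

\subsection{The trapped region of a non-compact data set}
We rely on the following theorem of Andersson and Metzger \cite[Theorem 1.3]{AM09}; see also \cite{Eic10}.

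\begin{theorem}\label{thm:AM}
Let $\Omega$ be a compact smooth domain in an initial data set, with $\theta>0$ on $\partial\Omega$. Let $D$ be the union of all smooth open sets in $\Omega$ whose boundary has $\theta\le0$. If $D$ is non-empty, then $\partial D$ is a smooth, closed, embedded, stable MOTS in the interior of $\Omega$.
\end{theorem}

\begin{proposition}\label{pro:hull}
Let $E$ be an open subset, possibly empty, of a non-compact initial data set. Let $T$ be the union of all caps over $E$.
\begin{enumerate}
\item $E\subset T$, and every compact subset of $T$ lies in a single cap.
\item If $D$ is a bounded open set with smooth boundary and $\theta<0$ on $\partial D\setminus T$, then $D\subset T$.
\item In $M\setminus\ov E$, the set $T$ has smooth boundary, and this boundary is a stable MOTS (or is empty).
\end{enumerate}
\end{proposition}

\begin{proof}
We first explain how to merge domains. Let $D_1,\dots,D_m$ be bounded smooth open sets, put $O=E\cup D_1\cup\dots\cup D_m$, and assume that $\theta<0$ on each $\partial D_i\setminus O$. Choose $0\le a\in C_c^\infty(O)$ and then an arbitrarily small $\e>0$ such that $\theta-2a+2\e<0$ on each $\partial D_i$. Take a large compact smooth domain $\Omega$, and a function $b\geq0$ supported near $\partial\Omega$, such that $\partial\Omega$ has positive expansion for the data $(g,k+(\e+b-a)g)$. Let $D$ be given by Theorem \ref{thm:AM} for these data. It contains every $\ov{D_i}$, by the maximum principle. The set $\partial D\setminus E$ is disjoint from $O$, so there the original expansion is $-2\e-2b<0$. Thus $D$ is a cap. Away from $\ov E\cup\supp b$, its boundary is a stable MOTS for $(g,k+\e g)$.

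Small balls in $E$ are caps, so $E\subset T$. Cover $T$ by countably many caps and merge them successively. We obtain caps $T_j$ with $\ov{T_j}\subset T_{j+1}$ and $\bigcup T_j=T$. On any compact subset of $M\setminus\ov E$ and for large $j$, the surface $\partial T_j$ is a stable MOTS for $(g,k+\e_jg)$, where $\e_j\to0$. This proves (1). In (2), the compact subset of $\partial D$ where $\theta\geq0$ lies in some $T_j$, and we merge $D$ with that $T_j$.

To prove (3), let $p\in\partial T\setminus\ov E$. Near $p$ the surfaces $\partial T_j$ are embedded and pairwise disjoint, have uniformly bounded curvature, and accumulate at $p$. Hence there are normal coordinates $(y,z)\in\R^2\times\R$ at $p$ with the following property. For every small $\rho$ there is $\eta>0$ such that each point of $\partial T_j$ within distance $\eta$ of $p$ lies on a \textsl{sheet}. By this we mean a graph over $\{|y|<2\rho\}$, contained in $\partial T_j$, with $|z|\le C\rho^2$ and slope at most $C\rho$.

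We claim that $I=\{z\in(-\eta,\eta):(0,z)\in T\}$ is an interval if $\rho$ is small. Two points of $I$ lie in a common $T_j$. Each gap of $T_j$ between them on the axis is bounded by two sheets, with $T_j$ just below the lower one and just above the upper one. Thicken the slab between these sheets slightly into $T_j$, intersect it with $\{|y|<\rho+z^2/\rho\}$, and round the corners inside $T_j$. The lateral boundary of this neck has $\theta=-1/\rho+O(1)<0$. By (2) the neck lies in $T$, which proves the claim. (Necks are inserted for a similar purpose in \cite{AM09}.)

Sheets cross the axis at points of $I$ arbitrarily close to $0$, and $0\notin I$. So we may assume that $I=(-2c,0)$. The sheets are ordered by their heights on the axis. As the height increases to $0$, they converge smoothly to a graph $S$ through $p$. Choose a box $B$ around $p$ so small that every point of $B\cap\bigcup\partial T_j$ lies on a sheet with height in $(-c,0)$.

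The part of $B$ above $S$ meets no $\partial T_j$ and contains points of the axis outside $T$. Hence it is disjoint from $T$. A point of $B$ below $S$ lies below a sheet $S'$ close to $S$, of height $z'<0$. For large $j$ the set $T_j$ contains $\{0\}\times[-c,z']$. Then $\partial T_j$ misses the part of $B$ below $S'$, which is therefore contained in $T_j$. Thus $T\cap B$ is exactly the region below $S$.

Over any compact domain of $\partial T\setminus\ov E$, the innermost sheets of $\partial T_j$ form graphs that converge smoothly to $\partial T$, with the same orientation. So $\partial T$ is a MOTS there, and it is stable by continuity of the principal eigenvalue.
\end{proof}

\begin{lemma}\label{lem:push}
Let $\Sigma=\partial E$ be a dividing surface with $\theta\le0$ and $\theta\not\equiv0$. Then $\ov E\subset T$. In particular, $\partial T$ is a properly embedded stable MOTS in $M_+\setminus\Sigma$, or is empty.
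\end{lemma}

\begin{proof}
A small bump near a point where $\theta<0$ shows that the open set $T\cap\Sigma$ is non-empty. Let $p$ be in its closure. Pick $o\in T\cap\Sigma$ near $p$, let $d$ be the distance to $o$ in $\Sigma$, and pick small radii $\rho'<\rho$ with $\{d\le\rho'\}\subset T$ and $d(p)<\rho$. Put $w=e^{-\lambda d^2}-e^{-\lambda\rho^2}$. The linearization of $\theta$ is $-\Delta$ plus lower order terms. So for large $\lambda$ and then small $\e$, the normal graph of $\e w$ has $\theta<0$ over $\{\rho'\le d\le2\rho\}$ and lies in $T$ over $\{d\le\rho'\}$. Close it up inside $E$. Proposition \ref{pro:hull}(2) gives $p\in T$. Since $\Sigma$ is connected, $\Sigma\subset T$.
\end{proof}

\subsection{Proof of Theorem 1, part (1)}
By Lemmas \ref{lem:stable} and \ref{lem:inf}, $\Sigma$ is a flat cylinder with $Q=0$. Fix a compact connected domain $\Omega\subset\Sigma$ containing a loop that is not contractible in $M_+$. Fix an interior point $o\in\Omega$, and let $d$ be the distance to $o$ in $\Sigma$. We use Fermi coordinates $(y,z)$ near $\Omega$, where $y\in\Sigma$ and $z\in[-\eta,\eta]$ is the signed distance, positive in $M_+$.

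\smallskip
\textsl{Step 1: boundaries that pass close to $\Sigma$.} Let $(g',k')$ be data that agree with $(g,k)$ outside a fixed compact set. Suppose that the corresponding set $T'$ of Proposition \ref{pro:hull} contains $\ov E$. Define
\[
w'(y)=\sup\{s\le\eta:\{y\}\times[0,s)\subset T'\}.
\]
We claim that there is $\tau>0$ with the following property. If $(g',k')$ is $\tau$-close to $(g,k)$ in $C^3$, and $w'(y_0)<\tau$ for some $y_0\in\Omega$, then $w'$ is smooth on $\Omega$ and its graph lies in $\partial T'$.

Indeed, the piece of $\partial T'$ through $(y_0,w'(y_0))$ has bounded curvature and does not cross $\Sigma$. So it is a graph over a disc of fixed radius about $y_0$. Its normal points upwards, because $T'$ lies directly below it. By compactness and the strong maximum principle, this graph tends to $\Sigma$ in $C^2$ as $\tau\to0$. Any other piece of $\partial T'$ squeezed between it and $\Sigma$ over a smaller disc would also be graphical, and would pass below $(y_0,w'(y_0))$, which is impossible. So on the smaller disc the graph is that of $w'$. A finite chain of such discs covers $\Omega$, and the claim follows.

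The component of $\partial T'$ containing this graph lies in $M_+$ and contains a loop that is not contractible in $M_+$. Hence it is not simply connected.

\smallskip
\textsl{Step 2: a rising floor.} Let $b(s)=e^{-1/s}$ for $s>0$ and $b(s)=0$ otherwise. For small $t>0$ set
\[
\beta_t=b(t-z-d^2)\,b(t+z),\qquad F_t=\{\beta_t>0\}=\{-t<z<t-d^2\}.
\]
For the data $(g,k-\beta_tg)$, the expansion of any surface is $\theta-2\beta_t$. Let $T_t$ be the union of the caps over $E$ for these data. The sets $T_t$ increase with $t$, and they contain $\ov E$ by Lemma \ref{lem:push}.

We have $\ov{F_t}\not\subset T_t$. Otherwise $\ov{F_t}$ would lie in a single cap for the modified data. Since $\beta_t$ vanishes on its boundary, this would be a cap for $(g,k)$ containing $o$, contrary to the hypothesis.

As $t\to0$, we have $\beta_t\to0$ smoothly. So there is $t_0>0$ such that Step 1 applies for $0<t<t_0$. It gives smooth functions $w_t>0$ on $\Omega$, non-decreasing in $t$, with $\min(w_t+d^2)\le t$.

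\smallskip
\textsl{Step 3: the boundary rests on the floor.} We claim that
\begin{equation}\label{eq:touch}
\min_\Omega\,(w_t+d^2)=t .
\end{equation}
Suppose instead that $(y_0,w_t(y_0))\in F_t$. Choose $z_1$ slightly larger than $w_t(y_0)$, so that $(y_0,z_1)\in F_t\setminus\ov{T_t}$. For small $\rho$ and large $\lambda$, define
\[
\xi=\rho^2(1+z)-\operatorname{dist}_\Sigma(y,y_0)^2,\qquad f=\zeta(z)\,b(\xi/\lambda).
\]
Here $\zeta\geq0$ equals $1$ near $[0,z_1]$ and is supported in $(-\rho,z_1+\rho)$. Fix $\rho$ so small that $\supp f\subset F_t$ and that $\supp f\cap\{z\geq z_1\}$ misses $\ov{T_t}$. The function $\xi$ has no critical points. The ratio of the second to the first derivative of $s\mapsto b(s/\lambda)$ is $\lambda/s^2-2/s$. So for large $\lambda$,
\begin{equation}\label{eq:sub}
\Delta f>|k||\nabla f|\qquad\text{on }\{f>0\}\cap\{0\le z\le z_1\}.
\end{equation}

Let $v=1-\delta f$ and $(g',k')=(v^4g,v^2k)$. The conformal transformation laws give
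\[
v^2\theta'=\theta+4v^{-1}\partial_\nu v,\qquad
v^4\big(\mu'-|J'|_{g'}\big)\geq\mu-|J|+4\delta v^{-1}\big(\Delta f-|k||\nabla f|\big).
\]
On $\Sigma$ we have $\partial_zf\geq0$, with strict inequality at $y_0$. Hence $\ov E\subset T'$ by Lemma \ref{lem:push}. For small $\delta$ we also have $4|\nabla v|/v\le2\beta_t$ everywhere. Then every cap for $(g',k')$ is a cap for $(g,k-\beta_tg)$, and therefore $T'\subset T_t$.

It follows that $\partial T'\subset\ov{T_t}\setminus\ov E$. On this set the primed data satisfy the DEC, strictly where $f>0$, by \eqref{eq:sub}. Moreover $0<w'(y_0)\le w_t(y_0)$. By Step 1, for small $\delta$ the component of $\partial T'$ through $(y_0,w'(y_0))$ is a complete stable MOTS that is not simply connected. Since $f>0$ at that point, this contradicts Lemma \ref{lem:inf}(2). Thus \eqref{eq:touch} holds.

Consequently $F_t\subset T_t$, and $\beta_t$ vanishes to infinite order along $\partial T_t$. So $\partial T_t$ is a stable MOTS for the \textsl{original} data. Let $\Sigma_t$ be its component containing the graph of $w_t$, and put $\Sigma_0=\Sigma$, $w_0=0$. By Lemma \ref{lem:inf}, each $\Sigma_t$ is flat and has $\chi=0$ and $\mu+J(\nu)=0$. Together with the DEC, the last identity gives $J=-\mu\nu^\flat$.

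\smallskip
\textsl{Step 4: the foliation.} The surfaces $\Sigma_t$ lie in the boundaries of nested sets, and they are distinct by \eqref{eq:touch}. By the strong maximum principle they are pairwise disjoint.

The function $w_t$ depends continuously on $t$. Indeed, a one-sided limit of $w_s$ as $s\to t$ solves the MOTS equation, is ordered with respect to $w_t$, and satisfies \eqref{eq:touch}. The two solutions touch at a point where the larger one attains the minimum in \eqref{eq:touch}, so they coincide.

Fix $t\geq0$ and a compact disc in $\Sigma_t$ containing $(o,w_t(o))$. For $s$ near $t$, the curvature estimate and the maximum principle show that $\Sigma_s$ contains the normal graph of a small function $f_s$ over this disc. For $s>s'$ the difference $f_s-f_{s'}$ is a positive solution of a linear elliptic equation with uniformly controlled coefficients. By the Harnack inequality and interior estimates, its $C^1$ norm on a smaller disc is bounded by a constant times its value at any point there.

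It follows that the graphs fill a neighbourhood of the smaller disc in $M_+$, and that their normals form a Lipschitz vector field. Thus $U=\bigcup_{0\le t<t_0}\Sigma_t$ is open in $M_+$ and $\nu$ is locally Lipschitz on $U$. Each leaf meets each of these neighbourhoods in at most one graph. So the functions $f_s$ patch together over any compact domain of $\Sigma_t$.

Let $p\in\Sigma_t$. As $s\to t$, the quotients $f_s/f_s(p)$ subconverge to a positive solution of $L\varphi=0$ on $\Sigma_t$. By Lemma \ref{lem:inf}(2), $\nabla\log\varphi=X$. Hence the derivative of $\nu$ at $p$ in the normal direction is $-X$. In tangential directions it is $A=-k|_{\Sigma_t}$. So \eqref{eq:parallel} holds almost everywhere. Its right-hand side is a smooth function of position and of $\nu$, and by bootstrapping $\nu$ is smooth. This completes the proof. \qed

\subsection{Proof of Theorem 1, part (2)}
On $S^2\times\R$ take coordinates $x\in[-1,1]$, $\omega\in\R/2\pi\mathbb Z$ and $z\in\R$, where $x=\pm1$ at the poles. Set $G=9(1-x^2/4)$ and
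\[
g=9\Big(\frac14+\frac{x^4}{1-x^6}\Big)dx^2+(1-x^6)\,d\omega^2+G\,dz^2,\qquad u=xe^z,\qquad k=-\frac{\nabla^2u}{|\nabla u|}.
\]
Smoothness at the poles is checked below. The function $u$ has no critical points. The data are invariant under translations in $z$, hence complete.

The level sets of $u$ have $\chi=0$ for the normal $V=\nabla u/|\nabla u|$. So $V$ and $-V$ calibrate the cylinder $\Sigma=\{x=0\}$ on its two sides. If a cap $D$ met $\Sigma$, then $u$ would attain a positive maximum over $\ov D\cap M_+$ at a point of $\partial D$. Comparison with the level set gives $\theta\geq0$ there, a contradiction. So $\Sigma$ is weakly outermost, and in the same way weakly innermost.

The reflection $x\mapsto-x$ sends $(g,k)$ to $(g,-k)$, so it remains to study $\{x>0\}$. Let $\gamma=ds^2+\tanh^2\!s\,d\omega^2$ be the cigar metric on $\R^2$, and put
\[
x=(\cosh s)^{-1/3},\qquad h=6\log\cosh s,\qquad \phi=\tfrac12(h-G).
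\]
The Gauss curvature of $\gamma$ is $K=2x^6$, and $\Delta_\gamma h=6K$. Also $d\phi=-G\,dx/x$, so
\[
\Lambda:=G-|d\phi|^2_\gamma=G-\tfrac19G^2(1-x^6)>0.
\]
On $\R^2\times\{u>0\}\times\R$ consider the Lorentzian metric
\[
\mathbf g=\gamma+2\,du\,dv+u^{-2}h\,du^2,
\]
and write $w=\log u$. The hypersurface $v=\phi/u$ has induced metric $\gamma+2\,d\phi\,dw+G\,dw^2$, which is smooth and positive definite. Substituting $w=z+\log x$ turns it into $g$. The null vector field $\partial_v$ is the gradient of $u$ and is parallel. Hence the second fundamental form of the hypersurface is $-\nabla^2u/|\nabla u|$, for a suitable unit normal $n$.

The Ricci tensor of $\mathbf g$ is $K\gamma-\frac12\Delta_\gamma h\,dw^2$. So its Einstein tensor is
\[
\mathbf G=K\,(\gamma-\mathbf g-3\,dw^2).
\]
We have $dw(n)^2=1/\Lambda$ and $1+\gamma(n,n)=G/\Lambda$. Since $\mu=\mathbf G(n,n)$ and $|J|^2-\mu^2$ is the Lorentzian square of $\mathbf G(n,\cdot)$, we obtain
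\[
\mu=K(G-3)/\Lambda,\qquad \mu^2-|J|^2=K^2(G-6)/\Lambda .
\]
Both are positive, because $G\geq27/4$. Thus $\mu>|J|$ off $\Sigma$, and the DEC holds on $\Sigma$ by continuity. \qed

\section{Embedding of the exterior in Minkowski spacetime}\label{sec:af}

Throughout this section, $(M,g,k)$ and $\Sigma$ are as in Theorem 2. We begin with the shape of $\Sigma$ at infinity. For decay of order one, the description of $\Sigma$ in the next lemma is contained in \cite[Section 4]{Car16}.

\begin{lemma}\label{lem:end}
The surface $\Sigma$ is diffeomorphic to $\R^2$ and has $\chi=0$. The end of $M$ in which it diverges has asymptotically flat coordinates $x=(y,x^3)$ of order $q$ in which $M_+=\{x^3\geq0\}$.
\end{lemma}

\begin{proof}
The curvature estimate gives $|A|\le C/r$, and the MOTS equation then gives scale-invariant $C^{2,\alpha}$ bounds. By Lemma \ref{lem:inf}(1), $\int|\chi|^2<\infty$. Since $r|k|\to0$, it follows that $r|A|\to0$. The same then holds for the Euclidean second fundamental form $A_0$.

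Given $\e>0$, the Euclidean Hessian of $r^2/2$ on $\Sigma\cap\{r\geq R\}$ is therefore at least $1-\e$ for large $R$. Integrating along a shortest path from $\{r=R\}$, we get $r|\nabla^\Sigma r|\geq(1-\e)(r-R)$. Hence $|\nabla^\Sigma r|\to1$.

So $\Sigma$ meets large coordinate spheres transversally in a fixed number $n_0\geq1$ of closed curves. After rescaling to the unit sphere, their geodesic curvature tends to zero. Being embedded, each is close to a great circle traversed once. Thus $\Sigma$ has quadratic area growth. If $p_0$ denotes its genus, the Gauss--Bonnet formula gives
\[
\lim_{R\to\infty}\int_{\Sigma\setminus\{r>R\}}K=4\pi(1-p_0-n_0).
\]
Radial logarithmic cut-off functions in \eqref{eq:stab} now give $\int Q\le4\pi(1-p_0-n_0)$. Hence $p_0=0$, $n_0=1$ and $\chi=0$.

In particular $A_0=O(r^{-1-q})$, so the Euclidean normal converges at the rate $r^{-q}$. After a rotation, the end of $\Sigma$ is a graph $x^3=h(y)$ with upward normal and $Dh=O(r^{-q})$. The equation $\chi=0$ expresses $D^2h$ as a linear function of $(\partial g,k)$, with coefficients depending smoothly on $g$ and $Dh$. Hence $h=O_3(r^{1-q})$. Finally, replace $x^3$ by $x^3-\zeta(x/r)h(y)$, where $\zeta$ equals $1$ near the equator and $0$ near the poles.
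\end{proof}

In these coordinates extend $\nu$ as $\nabla x^3/|\nabla x^3|$. Let $\vartheta=\Div\nu+P(\nu)$ be the expansion of the horizontal planes. Then $\vartheta=O_1(r^{-1-q})$, and $\vartheta=0$ on $\{x^3=0\}$. Therefore, for $t\ge 0$ and $t+|y|$ large,
\begin{equation}\label{eq:decay}
|\vartheta(y,t)|\le Ct\,(t+|y|)^{-2-q}.
\end{equation}
In particular $\vartheta$ is integrable on $\Pi_t=\{x^3=t\}$, and $\int_{\Pi_t}|\vartheta|\le Ct^{1-q}$ for large $t$.

\begin{proposition}\label{pro:mass}
The limit
\begin{equation}\label{eq:mass}
m_+=-\frac1{8\pi}\lim_{t\to\infty}\int_{\Pi_t}\vartheta\,dA
\end{equation}
exists and is non-negative. If $m_+=0$, then \textup{(c)} and the last assertion of Theorem 2 hold.
\end{proposition}

Since $q>1/2$, multiplying $dA$ by a factor $1+O(r^{-q})$ does not change the limit. We postpone the proof of the proposition and first derive the opposite inequality from each of (a) and (b).

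\begin{lemma}\label{lem:a}
If $\Sigma$ is weakly outermost, then $m_+\le0$.
\end{lemma}

\begin{proof}
Suppose that $m_+>0$. We shall bend a distant plane into an outer trapped surface that descends to $\Sigma$. For large $t$, put
\[
\eta=y/t,\qquad s=(1+|\eta|^2)^{1/2},\qquad \alpha=q/2,\qquad \Theta(\eta)=t^{1+q}\vartheta(t\eta,t).
\]
By \eqref{eq:decay} and the bound on $\partial\vartheta$, we have $|\Theta|+|D\Theta|\le Cs^{-2-q}$. Hence the scale-invariant $C^{0,\alpha}$ norm of $\Theta$ on the disc of radius $s/2$ about $\eta$ is at most $Cs^{-2-\alpha}$. All constants are independent of $t$.

Let $U$ be the logarithmic potential on $\R^2$ with
\[
\Delta U=t^{1-q}\Theta+\alpha m_+s^{-2-\alpha},
\]
and set $w(y)=U(y/t)$. The number $c_t=\frac1{2\pi}\int\Delta U$ tends to $-4m_++m_+=-3m_+$. The integral formula for $U$ and the Schauder estimates give
\begin{equation}\label{eq:w}
|w-c_t\log s|\le Ct^{1-q},\qquad |Dw|\le Ct^{-q}s^{-1},\qquad |D^2w|\le Ct^{-1-q}s^{-2}.
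\end{equation}

Consider the graph $x^3=t+w(y)$ over the set where $t+w\geq0$. On the vertical segment joining it to $\Pi_t$, the radius $r$ is comparable to $ts$. The expansion of the graph for the upward normal is
\[
\theta=\vartheta(y,t)-\Delta w+O\big(r^{-2-q}|w|+r^{-1-q}|Dw|+(r^{-q}+|Dw|^2)|D^2w|\big),
\]
where $\Delta$ is the Euclidean Laplacian in $y$. By \eqref{eq:w},
\[
\theta\le\big(-\alpha m_+t^{-2}+Ct^{-1-2q}\big)s^{-2-\alpha}.
\]
This is negative for large $t$, because $q>1/2$. Moreover $w\to-\infty$ as $|y|\to\infty$, because $c_t<0$.

Fix $R$ so large that the sphere $\{r=R\}$ has $\theta<0$ for the normal pointing towards the origin, and take $t$ much larger. The set $\{r>R,\ -1<x^3<t+w\}$ is bounded. After smoothing its boundary inside $\{x^3<0\}\subset E$, it is a cap that meets $\Sigma$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:b}
If $\Sigma$ is outer calibrated, then $m_+\le0$.
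\end{lemma}

\begin{proof}
Let $Z=\nu-V$. Since $|V|\le1$, we have $\langle Z,\nu\rangle\geq\frac12|Z|^2$ and $|P(V)-P(\nu)|\le C|k||Z|$. Let $f\geq0$ be compactly supported in the end of Lemma \ref{lem:end}. Subtracting the divergence theorem for $f\nu$ from \eqref{eq:cal}, we obtain
\begin{equation}\label{eq:diff}
-\int_{M_+}f\vartheta\le\int_{M_+}\langle Z,\nabla f\rangle+Cf|k||Z| .
\end{equation}

We take $f=\zeta h^2$ with $h=(\eta(y)-x^3/t)_+$. Here $\zeta$ is a radial cut-off function that vanishes for $r\le R$ and equals $1$ for $r\geq2R$, and $\eta:\R^2\to[0,1]$ has compact support. For large $R$, the integrand on the right of \eqref{eq:diff} is at most
\[
2|\nabla\zeta|+\zeta h\Big(C\big(|D\eta|+|k|\big)|Z|-\frac{|Z|^2}{2t}\Big)\le2|\nabla\zeta|+Ct\,\zeta h\big(|D\eta|^2+|k|^2\big).
\]
Therefore
\[
-\int_{M_+}f\vartheta\le CR^2+Ct^2\int_{\R^2}|D\eta|^2+CtR^{1-2q}.
\]

Let $\eta$ increase to $1$ along logarithmic cut-off functions. The middle term tends to zero. By \eqref{eq:decay} and dominated convergence, the left-hand side tends to $-\int\zeta(1-x^3/t)_+^2\vartheta$. By \eqref{eq:mass}, this equals $\frac{8\pi}3m_+t+o(t)$ as $t\to\infty$ with $R$ fixed. Dividing by $t$ gives $m_+\le CR^{1-2q}$, and we let $R\to\infty$.
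\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:mass}]
\textsl{Step 1: the inequality.} An oriented three-manifold is spin. Let $\mathbb S$ be the sum of two copies of its spinor bundle. Tangent vectors act on $\mathbb S$ by skew-Hermitian Clifford multiplication, and there is a parallel Hermitian involution $e_0$ that anticommutes with them. The endomorphisms $\sigma(Y)=Y\cdot e_0$ are Hermitian and satisfy $\sigma(Y)\sigma(Z)=-Y\cdot Z$. Define
\[
\ov\nabla_Y=\nabla_Y+\tfrac12\sigma(k(Y)),\qquad \ov D=\sum_ie_i\cdot\ov\nabla_{e_i}.
\]
To a spinor $\psi$ we associate $N=|\psi|^2$ and the vector $W$ with $\langle W,Y\rangle=\langle\sigma(Y)\psi,\psi\rangle$. Then $|W|\le N$. Witten's identity \cite{Wit81,PT82} states that
\begin{equation}\label{eq:witten}
|\ov\nabla\psi|^2-|\ov D\psi|^2+\tfrac12\big(\mu N+J(W)\big)=\Div\mathcal B,
\end{equation}
where $\mathcal B(Y)=\operatorname{Re}\langle\psi,\ov\nabla_Y\psi+Y\cdot\ov D\psi\rangle$. Let $\mathcal Q(\psi)$ be the integral of the left-hand side over $M_+$.

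Suppose that $\sigma(\nu)\psi=\psi$ along a surface $S$ with unit normal $\nu$. Then $W=N\nu$ on $S$, and
\begin{equation}\label{eq:bdry}
\mathcal B(\nu)=-\tfrac12\Div_SW-\tfrac12N\tr_Sk=-\tfrac12\theta|\psi|^2 .
\end{equation}

In the end of $M_+$ given by Lemma \ref{lem:end}, orthonormalize the coordinate frame, so that $e_3=\nu$. Take a unit spinor that is constant in this frame and fixed by $\sigma(\nu)$. Multiply it by a cut-off function supported in this end and equal to $1$ near infinity, and call the result $\psi_0$. Then $\ov\nabla\psi_0=O(r^{-1-q})$ is square integrable.

Integrate \eqref{eq:witten} for $\psi_0$ over $\{0\le x^3\le t,\ |y|\le\rho\}$. The flux through $\Sigma$ vanishes by \eqref{eq:bdry}, and the lateral flux is $O(t\rho^{-q})$. Let $\rho\to\infty$ and then $t\to\infty$. Using \eqref{eq:bdry} on $\Pi_t$, we see that the limit \eqref{eq:mass} exists and that $\mathcal Q(\psi_0)=4\pi m_+$.

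Lemma \ref{lem:dirac} provides $\psi\not\equiv0$ with $\ov D\psi=0$, $\sigma(\nu)\psi=\psi$ on $\Sigma$, and $\mathcal Q(\psi)=\mathcal Q(\psi_0)$. By the DEC,
\[
4\pi m_+\geq\int_{M_+}|\ov\nabla\psi|^2\geq0 .
\]

\smallskip
\textsl{Step 2: a product structure.} Assume from now on that $m_+=0$. Then $\ov\nabla\psi=0$. So $N>0$, and differentiation gives
\begin{equation}\label{eq:NW}
dN=-k(W,\cdot),\qquad \nabla W=-Nk .
\end{equation}
Thus $N^2-|W|^2$ is constant, and it vanishes on $\Sigma$. We redefine $\nu=W/N$ on all of $M_+$; then $\sigma(\nu)\psi=\psi$ everywhere. Since $|d\log N|\le|k|=O(r^{-1-q})$, the function $N$ is bounded between positive constants.

The one-form $W^\flat$ is closed, and $\Sigma$ is a leaf of the foliation it defines. The bounded vector field $W/N^2$ points into $M_+$ along $\Sigma$. Its flow $\Phi_t$ exists for all $t\geq0$ and preserves $W^\flat$. By \eqref{eq:NW}, it distorts lengths along leaves by a factor of at most $e^{Ct}$. Hence $\Phi_t(\Sigma)$ is complete, so it is a whole leaf.

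The map $\Phi:\Sigma\times[0,\infty)\to M_+$ is an injective local diffeomorphism. Its image is a union of leaves and also a union of flow lines, so it is closed as well as open. Thus $\Phi$ is a diffeomorphism, and $W=\nabla u$ where $u$ is the flow time.

\smallskip
\textsl{Step 3: the curvature.} Give $\mathbb V=\R e_0\oplus TM_+$ the Lorentzian metric for which $e_0$ is a unit time-like normal, and the connection
\[
\ov\nabla_Ye_0=k(Y),\qquad \ov\nabla_YZ=\nabla_YZ+k(Y,Z)e_0 .
\]
The components of its curvature $\mathcal R$ are the Gauss and Codazzi tensors
\begin{align*}
\ov R(a,b,c,d)&=\langle R(a,b)c,d\rangle+k(b,c)k(a,d)-k(a,c)k(b,d),\\
\ov C(a,b,c)&=(\nabla_ak)(b,c)-(\nabla_bk)(a,c).
\end{align*}
By \eqref{eq:NW}, the null section $\ell=Ne_0+W$ is parallel. The curvature of the spinor connection annihilates $\psi$, that is,
\[
\tfrac14\sum_{i,j}\ov R(a,b,e_i,e_j)\,e_i\cdot e_j\cdot\psi+\tfrac12\sum_i\ov C(a,b,e_i)\,\sigma(e_i)\psi=0 .
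\]
Take $e_3=\nu$ and project onto the two eigenspaces of $\sigma(\nu)$. Since $e_1\cdot e_2$ is skew-Hermitian, we find that for all $a,b,c$,
\[
\ov R(a,b,e_1,e_2)=0,\qquad \ov C(a,b,c)=-\ov R(a,b,\nu,c).
\]
The leaves have $A=-k$, so the first identity and the Gauss equation show that they are flat. Hence they are isometric to $\R^2$. Choose $e_1,e_2$ parallel along each leaf, with dual forms $e^1,e^2$. By the symmetries of $\ov R$, the two identities say that
\[
\mathcal R=\sum_{a,c=1}^2\mathsf S_{ac}\,(du\wedge e^a)\otimes(\ell\wedge e_c),\qquad \mathsf S_{ac}=N^{-2}\,\ov R(\nu,e_a,\nu,e_c).
\]
The matrix $\mathsf S$ is symmetric, and $\tr\mathsf S=-\mu/N^2\le0$.

Along a leaf, $\ov\nabla_{e_a}e_c$ is a multiple of $\ell$, so $\ell\wedge e_c$ is parallel. Also $du\wedge de^a=0$. The Bianchi identity for $\mathcal R$ therefore reduces to $e_1\mathsf S_{2c}=e_2\mathsf S_{1c}$. So on each leaf $\mathsf S=D^2F$, where $F$ is a superharmonic function on $\R^2$.

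The leaf is a bi-Lipschitz image of $\Sigma$ under a map of bounded displacement. Hence $|D^2F|=O(\rho^{-2-q})$, where $\rho$ is the intrinsic distance to a fixed point. So $DF$ differs from a constant vector by $O(\rho^{-1-q})$, and the divergence theorem gives $\int_{\R^2}\Delta F=0$. Thus $F$ is harmonic, and $D^2F=0$ by Liouville's theorem. We conclude that $\mathcal R=0$.

\smallskip
\textsl{Step 4: the embedding.} The Gauss and Codazzi equations hold on the simply connected manifold $M_+$. So there is an isometric immersion $\iota:M_+\to\R^{3,1}$ with second fundamental form $k$. It identifies $\ell$ with a constant null vector, and $u=\langle\ell,\iota\rangle$ after a translation. Each leaf is mapped into a null hyperplane. Its projection along $\ell$ is a local isometry between complete flat planes, hence a bijection. So $\iota$ followed by the projection to $\R^{3,1}/\R\ell$ is a diffeomorphism onto a half-space. In particular, $\iota$ is an embedding.
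\end{proof}

\begin{proof}[Proof of Theorem 2]
By Lemmas \ref{lem:a} and \ref{lem:b} and Proposition \ref{pro:mass}, each of (a) and (b) implies $m_+=0$, and hence (c) and the last assertion.

Conversely, assume (c), with embedding $\iota$. Since $\chi=0$ by Lemma \ref{lem:end}, the outgoing null normal of $\Sigma$ has a constant direction $\ell$. After a translation, $u=\langle\ell,\iota\rangle$ vanishes on $\Sigma$. It has no critical points and satisfies $\nabla^2u=-|\nabla u|k$. So its level sets are MOTS, and $V=\nabla u/|\nabla u|$ satisfies \eqref{eq:cal}. This is (b). The maximum principle argument from the proof of Theorem 1(2) gives (a).
\end{proof}

\begin{proof}[Proof of Corollary 3]
Apply Theorem 2 to $(M_+,g,k)$ and to $(M_-,g,-k)$. Then $M$ is simply connected and satisfies the Gauss and Codazzi equations. So it admits an isometric immersion in $\R^{3,1}$ with second fundamental form $k$. By Step 4 above, projection along $\ell$ maps $M_+$ and $M_-$ diffeomorphically onto complementary half-spaces of $\R^{3,1}/\R\ell$. Hence the immersion is an embedding onto an entire graph.
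\end{proof}

\appendix

\section{The Dirac--Witten equation on the exterior}

The following is the usual existence argument (compare \cite{BC05,ALM21}). We include it because the boundary of $M_+$ is not compact. The notation is that of the proof of Proposition \ref{pro:mass}.

\begin{lemma}\label{lem:dirac}
There is a smooth spinor $\psi\not\equiv0$ on $M_+$ such that $\ov D\psi=0$, $\sigma(\nu)\psi=\psi$ on $\Sigma$, and $\mathcal Q(\psi)=\mathcal Q(\psi_0)$.
\end{lemma}

\begin{proof}
Let $\mathcal H_0$ be the space of smooth compactly supported spinors $\phi$ on $M_+$ with $\sigma(\nu)\phi=\phi$ on $\Sigma$. By \eqref{eq:witten} and \eqref{eq:bdry}, $\mathcal Q(\phi)=0$ and $\mathcal Q(\psi_0+\phi)=\mathcal Q(\psi_0)$ for $\phi\in\mathcal H_0$. In particular, in $L^2$ norms,
\begin{equation}\label{eq:coer}
\|\ov\nabla\phi\|^2+\frac12\int_{M_+}\big(\mu N+J(W)\big)=\|\ov D\phi\|^2\le3\|\ov\nabla\phi\|^2,
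\end{equation}
where the integrand is non-negative.

Extend $r$ to a positive function on $M_+$. We claim that $\|\phi/r\|\le C\|\ov\nabla\phi\|$ on $\mathcal H_0$. On $\{r>R\}$ with $R$ large, this follows from Hardy's inequality along rays, since $|\nabla|\phi||\le|\ov\nabla\phi|+|k||\phi|$ and $r|k|\to0$. If it failed on the remaining compact set, Rellich's theorem would produce a non-zero $\ov\nabla$-parallel spinor vanishing on $\{r>R\}$. This is impossible because $M_+$ is connected.

Let $\mathcal H$ be the completion of $\mathcal H_0$ in the norm $\|\ov D\phi\|$. By orthogonal projection, there is $\phi\in\mathcal H$ such that $\Psi=\ov D(\psi_0+\phi)\in L^2$ is orthogonal to $\ov D\mathcal H_0$. The operator $\ov D$ is formally self-adjoint. The involution $\sigma(\nu)$ anticommutes with Clifford multiplication by $\nu$, and by $\nu\cdot Y$ for $Y$ tangent to $\Sigma$. So the boundary condition is local, elliptic and self-adjoint. By local boundary regularity for such conditions \cite{BC05,BB12}, $\Psi$ is smooth, satisfies the boundary condition, and solves $\ov D\Psi=0$.

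For radial cut-off functions $\zeta_R$ at scale $R$, we get
\[
\|\zeta_R\Psi/r\|\le C\|\ov D(\zeta_R\Psi)\|\le CR^{-1}\|\Psi\|.
\]
Hence $\Psi=0$. So $\psi=\psi_0+\phi$ solves the boundary value problem, and it is smooth by the same regularity theory. It is not zero, since $\phi/r\in L^2$ while $\psi_0/r\notin L^2$. Finally, \eqref{eq:coer} and the integrability of $\mu$ show that $\mathcal Q$ is continuous on $\psi_0+\mathcal H$. Therefore $\mathcal Q(\psi)=\mathcal Q(\psi_0)$.
\end{proof}

\end{document}
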